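\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\BU}{\boldsymbol{U}}
\newcommand{\Be}{\boldsymbol{e}}
\newcommand{\Bh}{\boldsymbol{h}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Rigidity of inflows in a sector]{Rigidity of steady Navier-Stokes inflows in a two-dimensional sector with arbitrarily large flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider steady Navier-Stokes flows in a plane sector of angle $2\alpha$ with no-slip walls. We prove that a flow which nowhere moves away from the vertex must be self-similar, and hence is the convergent Jeffery-Hamel flow. This holds for every flux $\Phi$ if $2\alpha\le 2\pi/3$, and for every angle if $|\Phi|\ge 12\alpha$. No smallness, symmetry or growth condition is imposed. As a consequence, the Jeffery-Hamel flow is the leading term, with a power rate, of every solution that has no backflow near infinity or near the vertex. We also obtain existence and uniqueness of inflows under small external forces, with no upper bound on the flux. The proof uses the stream function of the self-similar flow to define a coordinate on an arbitrary inflow.
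\end{abstract}

\maketitle

\section{Introduction and Main Results}

We study the steady Navier-Stokes system
\begin{equation}\label{NS}
-\Delta\Bu+\Bu\cdot\nabla\Bu+\nabla p=0,\qquad \Div\Bu=0
\end{equation}
in a plane sector, written in polar coordinates as
\[
K=\{(r,\theta): r>0,\ |\theta|<\alpha\},\qquad 0<\alpha<\pi .
\]
The velocity $\Bu=u^r\Be_r+u^\theta\Be_\theta$ satisfies the no-slip condition
\begin{equation}\label{BC}
\Bu=0\quad\text{for }\theta=\pm\alpha,\ r>0 .
\end{equation}
The flux
\[
\Phi=\int_{-\alpha}^{\alpha}u^r(r,\theta)\,r\,d\theta
\]
does not depend on $r$, and $|\Phi|$ is the Reynolds number of the flow.

The problem and the flux are invariant under the scaling $\Bu(x)\mapsto\lambda\Bu(\lambda x)$. Solutions fixed by this scaling are called self-similar (SS). They have the form $r^{-1}f(\theta)\Be_r$ and go back to Jeffery \cite{Jeffery}, Hamel \cite{Hamel} and Rosenhead \cite{Rosenhead}. Bang, Gui, Liu, Wang and Xie classified them by writing the angle and the flux as elliptic integrals in the roots of a cubic. Their results include the following.

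\begin{theorem}[\cite{BGLWX}]\label{known}
Let $\Phi<0$.
\begin{enumerate}
\item If $\alpha\le\pi/2$, there is exactly one SS solution with flux $\Phi$ and $f<0$ in $(-\alpha,\alpha)$. If $\alpha>\pi/2$, the same is true for $|\Phi|$ above a positive threshold, and there is none below it.
\item For every $\alpha$, there are infinitely many SS solutions with flux $\Phi$ whose profiles change sign.
\end{enumerate}
\end{theorem}

This classification takes self-similarity as a hypothesis. Two questions then arise. Must a solution in $K$ be self-similar? Do SS solutions give the leading terms of general solutions at infinity and at the vertex?

In $\mathbb R^n\setminus\{0\}$, the first question was raised by \v Sver\'ak \cite{Sverak} for solutions with $|\Bu|\le C/|x|$. The answer is positive for $n\ge4$ \cite{BGLWX2} and negative for $n=2$ \cite{GW1}. The second question is the analogue, for sectors, of the asymptotic part of Leray's problem in channels. Solutions close to Jeffery-Hamel flows have been constructed for small flux in \cite{GPS,RS,NSV,GW2,LP}. For sufficiently large Reynolds number, Gao and Xin \cite{GX} constructed a solution in a convergent nozzle near a Prandtl approximation, and determined its behavior at both ends. These results are perturbative. To our knowledge, it was not known whether a large convergent flow in a sector has to be the Jeffery-Hamel flow. For instance, it might oscillate periodically in $\log r$.

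We answer both questions in the following class, which extends the notion of pure inflow in \cite{BGLWX} to flows that need not be self-similar.

\begin{definition}
Let $0\le R_1<R_2\le\infty$ and $K(R_1,R_2)=K\cap\{R_1<r<R_2\}$. A solution in $K(R_1,R_2)$ is a \emph{pure inflow} if it is smooth up to the two walls for $R_1<r<R_2$, satisfies \eqref{BC} there, and has $u^r\le0$.
\end{definition}

Nothing is assumed about $u^\theta$, or about the behavior as $r\to R_1$ or $r\to R_2$. Throughout the paper we suppose that
\begin{equation}\label{H}
\text{either}\quad \alpha\le\frac\pi3\ \text{ and }\ \Phi<0,\qquad\text{or}\quad 0<\alpha<\pi\ \text{ and }\ \Phi\le-12\alpha .
\end{equation}
Our main result is a rigidity theorem.

\begin{theorem}\label{main1}
Assume \eqref{H}. There is exactly one pure inflow in $K$ with flux $\Phi$. It is self-similar, of the form $\BU=r^{-1}f(\theta)\Be_r$.
\end{theorem}

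\begin{remark}
By Part (2) of Theorem \ref{known}, uniqueness fails without the sign condition, even in the class $|\Bu|\le C/r$. By Part (1), some lower bound on $|\Phi|$ is necessary when $\alpha>\pi/2$. We do not claim that the constants in \eqref{H} are optimal. The bounded range $\alpha>\pi/3$, $-12\alpha<\Phi<0$ is not treated here, nor are outflows.
\end{remark}

The next theorem gives the asymptotic behavior. Its constants do not depend on the solution.

\begin{theorem}\label{main2}
Assume \eqref{H}. There are $\delta,C>0$, depending only on $\alpha$ and $\Phi$, such that every pure inflow in $K(R_1,R_2)$ with flux $\Phi$ satisfies
\[
r|\Bu-\BU|+r^2|\nabla(\Bu-\BU)|\le C\Big[\Big(\frac{R_1}{r}\Big)^{\delta}+\Big(\frac r{R_2}\Big)^{\delta}\Big]
\qquad\text{for } 2R_1\le r\le \frac{R_2}2 .
\]
\end{theorem}

\begin{remark}
Consider a solution in any domain that has $K(R,\infty)$ as an outlet, and suppose that its flux through this outlet satisfies \eqref{H}. Then $r|\Bu-\BU|+r^2|\nabla(\Bu-\BU)|\to0$ uniformly at infinity \emph{if and only if} $u^r\le0$ for all large $r$. The necessity holds because $f$ has simple zeros at the walls. In particular, in an aperture domain with $|\Phi|\ge6\pi$, every solution without backflow far upstream has the SS pure inflow as its upstream leading term. In \cite{BGLWX}, this leading term was identified for the symmetric solution of \cite{GPS} with small flux. We do not assert that every such domain carries a solution without backflow.
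\end{remark}

Finally, the inflow persists under small forces, and it stays unique among pure inflows of any size.

\begin{theorem}\label{main3}
Assume \eqref{H}, and let $\Bh$ be smooth with compact support in $\overline K\setminus\{0\}$. If $|\varepsilon|$ is small enough, the system \eqref{NS} with external force $\varepsilon\Bh$ has exactly one pure inflow in $K$ with flux $\Phi$. It satisfies
\[
r|\Bu-\BU|\le C|\varepsilon|\min\{r,r^{-1}\}^{\delta},
\]
where $\delta=\delta(\alpha,\Phi)>0$ and $C=C(\alpha,\Phi,\Bh)$.
\end{theorem}

As in \cite{BGLWX}, we describe the SS flow through its angle and flux integrals and the ordering of the roots of the cubic. Inverting its stream function gives the angle $Y$ at which the SS flow has carried a prescribed amount of flux. We evaluate $Y$ on the stream function of an arbitrary inflow and test the vorticity equation with the displacement $\theta-Y$. At large amplitude, the ordering of the roots makes the resulting density positive. At moderate amplitude we use a weighted form of the classical energy method, in which the cubic term has a favorable sign. The two ranges meet.

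The closest earlier work is that of Sha, Wang and Xie \cite{SWX}. They proved that bounded axisymmetric flows in a pipe with nonnegative axial velocity are Hagen-Poiseuille flows. Their square-root multiplier is the displacement multiplier for that problem, and their proof contains the same wall term as \eqref{wall} and a one-dimensional form of \eqref{Glaeser}. The linear ancestor of this multiplier is the quotient by the base velocity, used by McLeod \cite[Chapter 10]{HM} and in \cite{GI,GGKRS}. In a pipe, convection drops out of the identity and the shape of the profile does not depend on the flux. Both properties fail in a sector, where the equation also has a destabilizing linear term.

The paper is organized as follows. Section \ref{sec:red} rewrites the problem on a strip, and Section \ref{sec:SS} studies the SS inflow. The key estimate is proved in Sections \ref{sec:large} and \ref{sec:mod}. Theorem \ref{main1} is proved in Section \ref{sec:rig}, and Theorems \ref{main2} and \ref{main3} in Section \ref{sec:asy}.

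\section{Reduction of the problem to a strip}\label{sec:red}

Put $t=\log r$ and $S=\mathbb R\times(-\alpha,\alpha)$. From now on, $\nabla$, $\Div$ and $\Delta$ refer to the flat variables $(t,\theta)$. The stream function $\psi=\int_{-\alpha}^\theta ru^r\,d\theta$ satisfies $\psi_\theta=ru^r$ and $\psi_t=-ru^\theta$. Set
\[
W=\Delta\psi,\qquad V=(\psi_\theta,-\psi_t).
\]
The vorticity is $-e^{-2t}W$. Since $K$ is simply connected, the system \eqref{NS} with a force $\Bh$ is equivalent to
\begin{equation}\label{eq}
\cN[\psi]:=\Delta W-4W_t+4W+2\psi_\theta W-V\cdot\nabla W=G,
\end{equation}
where $G=e^{4t}\operatorname{curl}\Bh$. The no-slip and flux conditions become
\begin{equation}\label{bc}
\psi(t,-\alpha)=0,\qquad \psi(t,\alpha)=\Phi,\qquad \psi_\theta(t,\pm\alpha)=0 .
\end{equation}
For a pure inflow $\psi_\theta\le0$, and therefore $\Phi\le\psi\le0$. We shall often use the identities
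\begin{equation}\label{stress}
2\psi_\theta W=\Div\big(2\psi_t\psi_\theta,\ \psi_\theta^2-\psi_t^2\big),\qquad
2\psi_t W=\Div\big(\psi_t^2-\psi_\theta^2,\ 2\psi_t\psi_\theta\big).
\end{equation}

A function $\Psi(\theta)$ solves $\cN[\Psi]=0$ exactly when $f=\Psi'$ satisfies
\begin{equation}\label{ode}
f''+4f+f^2=b
\end{equation}
for a constant $b$. For inflows it is convenient to write $F=-f$, so that
\begin{equation}\label{odeF}
F''=-\kappa(F),\qquad \kappa(z):=b+4z-z^2 .
\end{equation}

\section{The self-similar pure inflow}\label{sec:SS}

This section collects what we need about the profile.

\begin{pro}\label{profile}
Assume \eqref{H}. There are $b\in\mathbb R$ and a solution $F$ of \eqref{odeF} such that
\[
F>0\ \text{ in }(-\alpha,\alpha),\qquad F(\pm\alpha)=0,\qquad F'(\pm\alpha)\ne0,\qquad \int_{-\alpha}^\alpha F\,d\theta=|\Phi| .
\]
Its amplitude $M=\max F$ has the following properties.
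\begin{enumerate}
\item $b>M^2-4M$. If $\alpha>\pi/3$, then $M>6$.
\item If $M\ge15$, then on $[-\alpha,\alpha]$ we have $\kappa(F)>0$ and
\[
\frac23\kappa(F)+F^2-4F-\frac{3(F')^2}{\kappa(F)}\ge10 .
\]
\item If $6\le M\le15$, then $F|F'|<2b$ on $[-\alpha,\alpha]$.
\end{enumerate}
\end{pro}

Existence is known from \cite{BGLWX}. We repeat the argument in the parameters $(M,b)$, since it also gives Part (1). The inequality $b>M^2-4M$ is the ordering $e_3<e_2=-M$ of the roots in that paper.

\begin{proof}
(i) Existence and Part (1). A solution with maximum $M$ satisfies $(F')^2=P(F)$, where
\begin{gather*}
P(z)=2\int_z^M\kappa(y)\,dy=(M-z)R(z),\\
R(z)=2b+4(M+z)-\tfrac23(M^2+Mz+z^2).
\end{gather*}
Since $R$ is concave, it is positive on $[0,M]$ exactly when $R(M)>0$ and $R(0)>0$, that is, when
\[
b>b_*(M):=\max\{M^2-4M,\ \tfrac13M^2-2M\}.
\]
For such $b$, the relation $|\theta|=\int_F^MP^{-1/2}dz$ defines an even solution, which is positive between two simple zeros. The angle and flux conditions read
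\[
I(M,b):=\int_0^M\frac{dz}{\sqrt{P(z)}}=\alpha,\qquad
J(M,b):=\int_0^M\frac{z\,dz}{\sqrt{P(z)}}=\frac{|\Phi|}2 .
\]
Both integrals are continuous, and $I$ decreases strictly to $0$ as $b$ increases to $\infty$.

Let $b\downarrow b_*(M)$. If $M\ge3$, then $P$ acquires a double root at $M$, so $I\to\infty$. If $M<3$, then $R(z)\to z\big(4-\frac23(M+z)\big)<4z$, so the limit of $I$ exceeds
\[
\int_0^M\frac{dz}{2\sqrt{z(M-z)}}=\frac\pi2 .
\]
Thus, if $\alpha\le\pi/2$ or $M\ge3$, the equation $I=\alpha$ has a unique solution $b(M)$, which is continuous in $M$.

Along this curve $2J<2\alpha M$. For $M\ge4$ we have $\kappa(0)>0$ and $\kappa(M)>0$. Then $\kappa>0$ on $[0,M]$, so $F$ is concave and $2J\ge\alpha M$. If $\alpha\le\pi/3$, the intermediate value theorem on $0<M<\infty$ gives every value of $|\Phi|$. If $\alpha>\pi/3$, the same theorem on $6\le M<\infty$ gives every $|\Phi|\ge12\alpha$, with $M>6$.

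(ii) Proof of Part (2). Here $b>11M\ge165$, and $\kappa>0$ on $[0,M]$. Let $0\le z\le y\le M$. If $z\ge2$, then $\kappa(y)\le\kappa(z)$. If $z\le2$, then $\kappa(y)\le b+4\le\frac{10}9b\le\frac{10}9\kappa(z)$. Hence $9P(z)\le20(M-z)\kappa(z)$, and
\begin{align*}
3\Big(\frac23\kappa(z)+z^2-4z-\frac{3P(z)}{\kappa(z)}\Big)
&=2b+z^2-4z-\frac{9P(z)}{\kappa(z)}\\
&\ge22M-4z-20(M-z)\ge2M\ge30 .
\end{align*}

(iii) Proof of Part (3). Write $b=b_0+\beta$, with $b_0=M^2-4M$ and $\beta>0$. Then
\[
P(z)=P_0(z)+2\beta(M-z),\qquad P_0(z)=\tfrac23(M-z)^2(z+2M-6).
\]
For $x=z/M\in[0,1]$ we have $x^2(1-x)^2\le\frac1{16}$ and $x^3(1-x)^2\le\frac{108}{3125}<\frac1{28}$. Therefore
\[
z^2P_0(z)\le M^4\Big(\frac{3M}{28}-\frac14\Big)<4M^4\Big(1-\frac4M\Big)^2=4b_0^2 .
\]
For the strict inequality, note that $(1-4/M)^2$ is concave for $M\ge6$. So it suffices to check $M=6$ and $M=15$, where it reads $\frac{11}{28}<\frac49$ and $\frac{19}{14}<\frac{484}{225}$. Next, $M^2\le27(M-4)$ on $[6,15]$, which gives
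\[
2\beta z^2(M-z)\le\tfrac8{27}\beta M^3\le8\beta b_0 .
\]
Adding the two bounds yields $z^2P(z)<4b^2$.
\end{proof}

We fix this profile and put $f=-F$, $\Psi(\theta)=\int_{-\alpha}^\theta f$ and $\BU=r^{-1}f\Be_r$.

\begin{definition}
A function $\psi\in C^\infty(\overline S)$ is \emph{admissible} if all its derivatives are bounded, it satisfies \eqref{bc}, and $\psi_\theta\le0$ and $\Phi<\psi<0$ in $S$. A \emph{current} is an expression
\[
\cJ(t)=\int_{-\alpha}^\alpha\Lambda\big(\theta,\psi,\nabla\psi,\nabla^2\psi,\nabla^3\psi\big)\,d\theta ,
\]
where $\Lambda$ is continuous for $|\theta|<\alpha$, $\Phi<\psi<0$, and the integrand is bounded on $S$ for each admissible $\psi$.
\end{definition}

Admissible functions are not required to solve any equation. For such a function define
\begin{equation}\label{mult}
g=\psi-\Psi,\qquad Y=\Psi^{-1}(\psi),\qquad
n=\begin{cases}\theta-Y,&M\ge15,\\ g,&M<15.\end{cases}
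\end{equation}
The multiplier $n$ is a continuous function of $(\theta,\psi)\in[-\alpha,\alpha]\times[\Phi,0]$. It vanishes exactly where $\psi=\Psi(\theta)$, and in particular on the walls. In the next two sections we find a constant $c>0$ and a current $\cJ$ such that
\begin{equation}\label{key}
c\int_{t_1}^{t_2}\!\!\int_{-\alpha}^{\alpha}n_\theta^2\,d\theta\,dt\le\int_{t_1}^{t_2}\!\!\int_{-\alpha}^{\alpha}n\,\cN[\psi]\,d\theta\,dt+\cJ(t_2)-\cJ(t_1)
\end{equation}
for all admissible $\psi$ and all $t_1<t_2$.

\section{Pure inflows of large amplitude}\label{sec:large}

The main result of this section is the following.

\begin{pro}\label{large}
The estimate \eqref{key} holds if $M\ge15$.
\end{pro}

In this section $f$, $F$ and their derivatives are evaluated at $Y$ unless an argument is shown. We write
\begin{gather*}
m=Y-\theta,\qquad (\xi,\eta)=\nabla Y,\qquad s=\xi^2+\eta^2,\\
\sigma=s-1,\qquad d=|\nabla m|^2=\xi^2+(\eta-1)^2 .
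\end{gather*}
The function $Y$ is smooth in $S$, and
\begin{equation}\label{rel}
\nabla\psi=f\nabla Y,\qquad W=f\Delta Y+f's,\qquad \sigma=d+2(\eta-1),\qquad \eta\ge0 .
\end{equation}
At wall points where the shear vanishes, $Y$ need not be smooth. The next lemma deals with this.

\begin{lemma}\label{walls}
Let $\psi$ be admissible. Then $\nabla Y$ and $f\nabla^2Y$ are bounded in $S$. For each $t$, as $\theta\to\pm\alpha$,
\[
\xi\to0,\qquad f\nabla^2Y\to0,\qquad \eta\to\eta_\pm(t)\ge0,\qquad W\to f'(\pm\alpha)\eta_\pm^2 .
\]
\end{lemma}

\begin{proof}
Extend $\psi$ by $0$ for $\theta<-\alpha$ and by $\Phi$ for $\theta>\alpha$. Then $v=-\psi$ and $v=\psi-\Phi$ are nonnegative $C^{1,1}$ functions on $\mathbb R^2$. If $\nabla v$ is $\lambda$-Lipschitz on the segment from $x$ to $x-\nabla v(x)/\lambda$, then Taylor's formula gives Glaeser's inequality
\begin{equation}\label{Glaeser}
|\nabla v(x)|^2\le2\lambda v(x).
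\end{equation}
The only zeros of the profile are the simple zeros $\pm\alpha$, so $\min\{-\psi,\psi-\Phi\}\le Cf^2$. Hence $\nabla Y=\nabla\psi/f$ is bounded, and so is
\[
f\nabla^2Y=\nabla^2\psi-f'\,\nabla Y\otimes\nabla Y .
\]

Fix a point on a wall, and let $v$ be the function that vanishes on that wall. At this point $\psi_{tt}=\psi_{t\theta}=0$.

{\bf Case 1.} $\psi_{\theta\theta}\ne0$ at the point. Then $\sqrt v$ is smooth up to the wall nearby. The function $|\Psi(\theta)-\Psi(\pm\alpha)|^{1/2}$ is smooth up to $\pm\alpha$, with nonzero derivative. Thus $Y$ is smooth up to the wall and constant on it, which gives the first three limits.

{\bf Case 2.} $\psi_{\theta\theta}=0$ at the point. Then $\nabla\psi$ and $\nabla^2\psi$ vanish there. For every $\lambda>0$, \eqref{Glaeser} therefore holds in some neighborhood of the point. Thus $\nabla Y\to0$ and $f\nabla^2Y\to0$.

In both cases the last limit follows from \eqref{rel}.
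\end{proof}

\begin{lemma}\label{identity}
Let $H=\frac13(\Delta Y)^2+\frac23|\nabla^2Y|^2$. Then, in $S$,
\begin{equation}\label{id}
m\,\cN[\psi]=fH-\tfrac13f''(\sigma^2+2d)+2f'\xi\sigma-\big(4f+f^2(1+\eta)\big)d+\Div X .
\end{equation}
Here $X=(X^t,X^\theta)$ is bounded, $\int X^t\,d\theta$ is a current, and
\begin{equation}\label{wall}
\lim_{\theta\to\pm\alpha}X^\theta=-\tfrac13f'(\pm\alpha)(\eta_\pm-1)^2(2\eta_\pm+1).
\end{equation}
\end{lemma}

\begin{proof}
Set $Z=\frac13f's\nabla Y+\frac23f\big(\Delta Y\,\nabla Y-\nabla^2Y\,\nabla Y\big)$. In its divergence the terms $f'\,\nabla^2Y(\nabla Y,\nabla Y)$ cancel, leaving
\[
\Div Z=\tfrac13f''s^2+f's\,\Delta Y+\tfrac23f\big((\Delta Y)^2-|\nabla^2Y|^2\big).
\]
Since $\Delta m=\Delta Y$, it follows from \eqref{rel} that
\begin{equation}\label{t1}
m\Delta W=fH-\tfrac13f''s^2+\Div\big(m\nabla W-W\nabla m+Z\big).
\end{equation}
Next, $\Div(f\xi\nabla Y)=\xi W+\frac12fs_t$ and $m_t=\xi$. Hence
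\begin{equation}\label{t2}
-4mW_t=2f'\xi\sigma+\Div(4f\xi\nabla Y)-\partial_t(4mW+2f\sigma).
\end{equation}
From $\nabla m\cdot\nabla\psi=f(s-\eta)=f(d+\eta-1)$ we get
\begin{equation}\label{t3}
4mW=-4f(d+\eta-1)+\Div(4m\nabla\psi).
\end{equation}
The first identity in \eqref{stress}, together with
\[
2\xi^2\eta+(\eta-1)(\eta^2-\xi^2)=(1+\eta)d+\eta-1,
\]
gives
\begin{equation}\label{t4}
2m\psi_\theta W=-f^2\big((1+\eta)d+\eta-1\big)+\Div\big[m\,(2\psi_t\psi_\theta,\ \psi_\theta^2-\psi_t^2)\big].
\end{equation}
Finally, $V\cdot\nabla Y=0$, so that $V\cdot\nabla m=\psi_t$. By the second identity in \eqref{stress},
\begin{equation}\label{t5}
-mV\cdot\nabla W=\Div\big[-mWV+\tfrac12(\psi_t^2-\psi_\theta^2,\ 2\psi_t\psi_\theta)\big].
\end{equation}

We now use the profile equation \eqref{ode}. Since $s^2=\sigma^2+2d+4\eta-3$, it gives
\begin{equation}\label{t6}
-\tfrac13f''s^2-(4f+f^2)(\eta-1)=-\tfrac13f''(\sigma^2+2d)-\partial_\theta\big(\tfrac13f'+bm\big).
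\end{equation}
Adding \eqref{t1}--\eqref{t5} and inserting \eqref{t6} proves \eqref{id}, with $X$ the sum of the displayed vector fields.

Second derivatives of $Y$ enter $X$ only through $f\nabla^2Y$. So Lemma \ref{walls} shows that $X$ is bounded and that $\int X^t\,d\theta$ is a current. At the walls $m$, $f$, $\nabla\psi$ and $f\nabla^2Y$ tend to zero. The remaining terms of $X^\theta$ are $-W(\eta-1)+\frac13f's\eta-\frac13f'$. Their limit is $-\frac13f'(\pm\alpha)(2\eta_\pm^3-3\eta_\pm^2+1)$, which is \eqref{wall}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Here $n=-m$, $f=-F$ and $f''=\kappa:=\kappa(F)>0$. Thus \eqref{id} becomes
\[
n\,\cN[\psi]+\Div X=FH+\Big(\frac\kappa3\sigma^2+2F'\xi\sigma\Big)+\Big(\frac23\kappa+F^2(1+\eta)-4F\Big)d .
\]
The first bracket is at least $-3(F')^2\xi^2/\kappa\ge-3(F')^2d/\kappa$. Since $FH\ge0$ and $\eta\ge0$, Part (2) of Proposition \ref{profile} yields
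\[
n\,\cN[\psi]+\Div X\ge10\,d\ge10\,n_\theta^2 .
\]
Integrate over $(t_1,t_2)\times(-\alpha',\alpha')$ and let $\alpha'\uparrow\alpha$, using dominated convergence. We have $f'(\alpha)>0>f'(-\alpha)$ and $\eta_\pm\ge0$. By \eqref{wall}, the wall contribution $X^\theta(t,\alpha)-X^\theta(t,-\alpha)$ is nonpositive. This proves \eqref{key} with $c=10$ and $\cJ=\int X^t\,d\theta$.
\end{proof}

\section{Pure inflows of moderate amplitude}\label{sec:mod}

We turn to the remaining amplitudes. From now on $f$ and $F$ are again evaluated at $\theta$.

\begin{pro}\label{moderate}
The estimate \eqref{key} holds if $6\le M<15$. It also holds if $M<6$ and $\alpha\le\pi/3$.
\end{pro}

By Part (1) of Proposition \ref{profile}, Propositions \ref{large} and \ref{moderate} cover all of \eqref{H}. In this section $\int$ denotes integration in $\theta$ over $(-\alpha,\alpha)$. We write $A\simeq B$ if $A-B$ is the $t$-derivative of a current. All currents below have integrands that are polynomials in $\psi$ and its derivatives, with coefficients smooth in $\theta$.

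\begin{lemma}\label{energy}
For every admissible $\psi$,
\[
\int g\,\cN[\psi]\simeq\int\Big(|\nabla^2g|^2+(F-\psi_\theta-4)|\nabla g|^2+F'g_tg_\theta\Big).
\]
\end{lemma}

\begin{proof}
Since $\cN[\Psi]=0$, we have
\[
\cN[\psi]=(\Delta^2g-4\Delta g_t+4\Delta g)+(2\psi_\theta W-2ff')-V\cdot\nabla W .
\]
The functions $g$, $\nabla g$ and $\nabla\psi$ vanish on the walls. Integration by parts gives
\[
\int g\,(\Delta^2g-4\Delta g_t+4\Delta g)\simeq\int\big(|\nabla^2g|^2-4|\nabla g|^2\big).
\]
Using \eqref{stress}, $\psi_t=g_t$ and $\psi_\theta=f+g_\theta$, we find
\begin{align*}
\int g\,(2\psi_\theta W-2ff')&\simeq-\int\big(2\psi_\theta g_t^2+(\psi_\theta^2-f^2-g_t^2)g_\theta\big)\\
&=-\int(\psi_\theta+f)|\nabla g|^2 .
\end{align*}
Finally $V\cdot\nabla g=f\psi_t$. Another use of \eqref{stress} gives
\[
-\int g\,V\cdot\nabla W\simeq\int f\psi_tW\simeq-\int f'g_t(f+g_\theta)\simeq\int F'g_tg_\theta .
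\]
The sum of these three relations is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moderate}]
The term $-\psi_\theta|\nabla g|^2$ in Lemma \ref{energy} is nonnegative. It therefore suffices to bound the quadratic expression
\[
Q=\int\Big(|\nabla^2g|^2+(F-4)|\nabla g|^2+F'g_tg_\theta\Big)
\]
from below by $c\int g_\theta^2$, up to the derivative of a current.

{\bf Case 1.} $6\le M<15$. If $\varphi(\theta)$ is smooth and vanishes at $\pm\alpha$, then \eqref{odeF} gives
\[
\int\Big((\varphi')^2+\Big(F-4-\frac bF\Big)\varphi^2\Big)=\int F^2\Big(\Big(\frac\varphi F\Big)'\Big)^2\ge0 .
\]
Apply this to $\varphi=g_t$ and to $\varphi=g_\theta$. By Part (3) of Proposition \ref{profile},
\[
Q\ge\int\Big(\frac bF-\frac{|F'|}2\Big)|\nabla g|^2\ge c\int g_\theta^2,\qquad c=\frac{\min(2b-F|F'|)}{2M}>0 .
\]

{\bf Case 2.} $M<6$ and $\alpha\le\pi/3$. Writing $F'=(F-2)'$, we obtain
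\[
\int F'g_tg_\theta\simeq-\int(F-2)g_tg_{\theta\theta}\ge-\frac12\int\big(g_{\theta\theta}^2+(F-2)^2g_t^2\big).
\]
For $0\le F\le6$ we have $F-4-\frac12(F-2)^2\ge-6$. Hence, up to the derivative of a current, $Q$ is at least
\[
Q_1=\int\Big(\frac12g_{\theta\theta}^2-4g_\theta^2+2g_{t\theta}^2-6g_t^2+g_{tt}^2\Big).
\]
The function $g_\theta$ has mean zero and equal values at $\pm\alpha$. Since $\pi/\alpha\ge3$, the Wirtinger and Poincar\'e inequalities give
\[
\int g_{\theta\theta}^2\ge9\int g_\theta^2,\qquad \int g_{t\theta}^2\ge\frac94\int g_t^2,\qquad \int g_\theta^2\ge\frac94\int g^2 .
\]
Consequently,
\begin{align*}
Q_1&\ge\int\Big(\frac12g_\theta^2-\frac32g_t^2+g_{tt}^2\Big)\simeq\int\Big(\frac12g_\theta^2+\frac32gg_{tt}+g_{tt}^2\Big)\\
&\ge\int\Big(\frac12g_\theta^2-\frac9{16}g^2\Big)\ge\frac14\int g_\theta^2 .
\end{align*}
In both cases, integration in $t$ gives \eqref{key}.
\end{proof}

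\section{Rigidity of pure inflows}\label{sec:rig}

To apply \eqref{key}, we show that pure inflows automatically obey scale-invariant bounds.

\begin{lemma}\label{apriori}
Let $\psi$ be a smooth solution of \eqref{eq}--\eqref{bc} for $|t|\le\frac12$, with $\Phi\le\psi\le0$. For every $k$, the $C^k$ norm of $\psi$ on $\{|t|\le\frac14\}$ is bounded in terms of $k$, $\alpha$, $\Phi$ and $\|G\|_{C^k}$.
\end{lemma}

\begin{proof}
Choose a cutoff $0\le\zeta(t)\le1$, supported in $|t|<\frac12$ and equal to $1$ for $|t|\le\frac13$. Put $A=\|\zeta^2W\|_{L^2}$ and $B=\|\zeta\nabla\psi\|_{L^2}$. Testing \eqref{eq} with $\phi=\zeta^4g$ gives
\[
\iint W\big(\Delta\phi+4\phi_t+4\phi+2\psi_\theta\phi+V\cdot\nabla\phi\big)=\iint G\phi .
\]
We have $|g|\le|\Phi|$ and $V\cdot\nabla g=f\psi_t$. So the bracket equals $\zeta^4W+O(\zeta^2+\zeta^3|\nabla\psi|)$, and
\[
A^2\le C(1+A+AB).
\]
On the other hand,
\[
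B^2=-\iint\big(\zeta^2\psi W+2\zeta\zeta'\psi\psi_t\big)\le C(A+B).
\]
Thus $B\le C(1+\sqrt A)$, and then $A+B\le C$. Since $\|\nabla^2(\zeta^2g)\|_{L^2}=\|\Delta(\zeta^2g)\|_{L^2}\le C$, the gradient $\nabla\psi$ is bounded in $L^q(\{|t|\le\frac13\})$ for every $q<\infty$.

By \eqref{stress} and $V\cdot\nabla W=\partial_t(\psi_\theta W)-\partial_\theta(\psi_tW)$, the function $\Delta^2\psi-G$ is a sum of derivatives of order at most two of linear and quadratic expressions in $\nabla\psi$. The local $L^q$ estimates for the Dirichlet problem for $\Delta^2$ \cite{ADN} now bound $\psi$ in $W^{2,q}$ on a smaller rectangle. Each repetition of this step gains one derivative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The flow $\BU$ is a pure inflow with flux $\Phi$. Let $\psi$ be the stream function of any other one. Lemma \ref{apriori}, applied to translates of $\psi$, shows that all its derivatives are bounded. Solutions of \eqref{eq} with $G=0$ are real analytic in $S$ \cite{Morrey}. So the nonconstant monotone function $\psi(t,\cdot)$ is strictly monotone, and $\psi$ is admissible.

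Since $\cJ$ is bounded, \eqref{key} and the Poincar\'e inequality give
\[
\iint_S(n^2+n_\theta^2)<\infty .
\]
Let $|t_j|\to\infty$. A subsequence of $\psi(t_j+\cdot,\cdot)$ converges in $C^k_{\rm loc}(\overline S)$ for all $k$. The multiplier $n$ of the limit vanishes, so the limit is $\Psi$. By dominated convergence, $\cJ(t)$ tends to the same number as $t\to+\infty$ and as $t\to-\infty$, namely the value of the current at $\Psi$.

Letting $t_1\to-\infty$ and $t_2\to+\infty$ in \eqref{key}, we obtain $n_\theta\equiv0$. Hence $n\equiv0$ and $\psi=\Psi$.
\end{proof}

The following consequence will be used twice.

\begin{lemma}\label{compact}
Let $\psi_j$ be smooth solutions of \eqref{eq}--\eqref{bc} on $\{|t|<L_j\}$ with right-hand sides $G_j$ and with $\partial_\theta\psi_j\le0$. If $L_j\to\infty$ and $G_j\to0$ in $C^\infty_{\rm loc}(\overline S)$, then $\psi_j\to\Psi$ in $C^\infty_{\rm loc}(\overline S)$.
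\end{lemma}

\begin{proof}
The sequence is precompact by Lemma \ref{apriori}. Every limit is the stream function of a pure inflow in $K$ with flux $\Phi$, so it equals $\Psi$.
\end{proof}

\section{Asymptotic behavior and flows with external forces}\label{sec:asy}

Write $\cN[\Psi+g]=\cL g+\cB(g,g)$, where $\cL$ is the linearization at $\Psi$ and
\[
\cB(v,w)=2v_\theta\Delta w-v_\theta\Delta w_t+v_t\Delta w_\theta .
\]
We use the H\"older spaces, with norms taken over the whole strip,
\[
\mathcal X=\{v\in C^{4,1/2}(\overline S): v=v_\theta=0\text{ on }\partial S\},\qquad \mathcal Z=C^{0,1/2}(\overline S).
\]
The bilinear map $\cB:\mathcal X\times\mathcal X\to\mathcal Z$ is bounded.

\begin{pro}\label{linear}
Assume \eqref{H}. Then $\cL:\mathcal X\to\mathcal Z$ is an isomorphism. Moreover, there are $\delta,\rho>0$ with the following property. If $\|v\|_{\mathcal X}\le\rho$ and $w$ is one of the weights $1$, $\cosh\delta t$, $1/\cosh\delta t$, then
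\[
w\big(\cL+\cB(v,\cdot)\big)w^{-1}:\mathcal X\to\mathcal Z
\]
is an isomorphism, and its inverse has norm at most $2\|\cL^{-1}\|$.
\end{pro}

\begin{proof}
The operator $\cL$ is $\Delta^2$ plus lower order terms, with smooth coefficients independent of $t$. We use the theorem of Maz'ya and Plamenevskii on elliptic problems in a cylinder (\cite{MP}; see also \cite[Chapter 3]{NP}). It states that such an operator is an isomorphism between these H\"older spaces if the homogeneous Dirichlet problem has no nonzero solution $e^{ikt}\varphi(\theta)$ with $k\in\mathbb R$. Taking real and imaginary parts, it suffices to show that every smooth, real, $t$-periodic $v\in\mathcal X$ with $\cL v=0$ vanishes.

Since $F$ has simple zeros at the walls, $|v_\theta|\le CF$. Hence $\psi=\Psi+\tau v$ is admissible for small $\tau$, and $\cN[\psi]=\tau^2\cB(v,v)$. Apply \eqref{key} over one period, so that the currents cancel. This gives
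\[
c\iint\Big(\frac{n_\theta}\tau\Big)^2\le C\sup|n|\longrightarrow0\qquad\text{as }\tau\to0 .
\]
In $S$, the quotient $n_\theta/\tau$ converges pointwise to $-(v/f)_\theta$ if $M\ge15$, and to $v_\theta$ if $M<15$. By Fatou's lemma this limit is zero. Both $v/f$ and $v$ vanish at the walls, so $v=0$.

For the second assertion, note that the conjugated operator differs from $\cL$ by $O(\delta+\rho)$ in operator norm. A Neumann series completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By scaling we may take $r=1$. Then $\psi$ is defined for $|t|<D$, where
\[
D=\min\{\log(1/R_1),\ \log R_2\}\ge\log2 .
\]
It suffices to prove that
\begin{equation}\label{goal}
|\nabla g(0,\theta)|+|\nabla^2g(0,\theta)|\le Ce^{-\delta D}.
\end{equation}
If $D=\infty$, this is Theorem \ref{main1}, so let $D<\infty$.

By Lemma \ref{compact}, for every $\rho'>0$ there is $L=L(\alpha,\Phi,\rho')$ such that $g$ and its derivatives up to order five are at most $\rho'$ on $\{|t|\le D-L\}$. We fix $\rho'$ below. If $D\le L+3$, then \eqref{goal} follows from Lemma \ref{apriori}.

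Otherwise, choose cutoffs $\zeta(t)$ and $\chi(t)$, with derivatives bounded independently of $D$ and $L$, such that
\begin{align*}
\zeta&=1\ \text{ for }|t|\le D-L-2,& \zeta&=0\ \text{ for }|t|\ge D-L-1,\\
\chi&=1\ \text{ for }|t|\le D-L-1,& \chi&=0\ \text{ for }|t|\ge D-L .
\end{align*}
We fix $\rho'$ so small that $\|\chi g\|_{\mathcal X}\le\rho$. Since $\cL g+\cB(g,g)=0$, the function
\[
E=\cL(\zeta g)+\cB(\chi g,\zeta g)
\]
is supported in $D-L-2\le|t|\le D-L-1$, and $\|E\|_{\mathcal Z}\le C$. Proposition \ref{linear} with $w=1/\cosh\delta t$ gives
\[
\|w\zeta g\|_{\mathcal X}\le C\|wE\|_{\mathcal Z}\le Ce^{-\delta D}.
\]
This implies \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $G=e^{4t}\operatorname{curl}\Bh$, which has compact support in $\overline S$.

{\bf Step 1.} {\it Existence.} By Proposition \ref{linear} and the inverse function theorem, there is $\rho_0\in(0,\rho]$ such that, for small $|\varepsilon|$, the equation
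\[
\cL g+\cB(g,g)=\varepsilon G
\]
has exactly one solution with $\|g\|_{\mathcal X}<\rho_0$. It is smooth by elliptic regularity, and $\|g\|_{\mathcal X}\le C|\varepsilon|$. For small $|\varepsilon|$ we then have $|g_\theta|\le C|\varepsilon|(\alpha-|\theta|)\le F$. So $\Psi+g$ defines a pure inflow.

{\bf Step 2.} {\it Decay.} Take $w=\cosh\delta t$. By Proposition \ref{linear}, there is $\tilde g\in\mathcal X$ with $\|\tilde g\|_{\mathcal X}\le C|\varepsilon|$ and
\[
\big(\cL+\cB(g,\cdot)\big)(\tilde g/w)=\varepsilon G .
\]
The operator $\cL+\cB(g,\cdot)$ is injective on $\mathcal X$, so $g=\tilde g/w$. This is the stated estimate.

{\bf Step 3.} {\it Uniqueness.} Let $\varepsilon_j\to0$, and let $\psi_j$ be the stream functions of arbitrary pure inflows with forces $\varepsilon_j\Bh$ and flux $\Phi$. Lemma \ref{compact} applies to $\psi_j(t_j+\cdot,\cdot)$ for every choice of $t_j\in\mathbb R$. Hence $\|\psi_j-\Psi\|_{\mathcal X}\to0$. It follows that, for small $|\varepsilon|$, every pure inflow satisfies $\|\psi-\Psi\|_{\mathcal X}<\rho_0$. It therefore coincides with the solution of Step 1.
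\end{proof}

\end{document}
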